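\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amsthm, amssymb, a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{construction}{Construction}

\def\C{\mathbb{C}}
\def\e{\mathbf{e}}
\def\s{\sigma}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\title{Dimension and uniqueness for general strength decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d \ge 3$, and let the number $n$ of variables be large in terms of $d$. We show that for every $r$ below the generic strength, and every choice of degrees of the factors, the degree-$d$ forms $g_1h_1+\dots+g_rh_r$ make up a variety of the conjectured dimension, and a general such form determines the ideal generated by its factors. When all the products have the same pair of degrees we also treat longer sums, and prove the two-factor case of a conjecture of Catalisano, Geramita, Gimigliano, Harbourne, Migliore, Nagel and Shin for all $r$ outside a window of relative width $o(1)$. The main ingredient is a proof that, in any fixed degree and away from an explicit threshold, general forms in many variables have the Hilbert function predicted by Fr\"oberg.
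\end{abstract}

\tableofcontents

\section{Introduction}

We write $[k]=\{1,\dots,k\}$ and $S=\C[x_1,\dots,x_n]$. A subscript $j$ on a graded object denotes its part of degree $j$. A property holds for a \emph{general} point of an irreducible variety if it holds on a non-empty Zariski open subset.

Sums of products are well understood in degree $2$. If $2r<n$, then the sums of $r$ products of two linear forms are the quadratic forms of rank at most $2r$. They make up a variety of codimension $\binom{n-2r+1}{2}$, and a general one determines the span of its $2r$ factors. We will extend these two facts to higher degrees.

\begin{definition}
Let $d\ge 3$. A \emph{type} of \emph{length} $r$ is a sequence $\e=(e_1,\dots,e_r)$ of integers with $1\le e_i\le d/2$. A \emph{decomposition of type $\e$} of $f\in S_d$ is an expression
\begin{equation}\label{decomposition}
f=g_1h_1+\dots+g_rh_r,\qquad g_i\in S_{e_i},\quad h_i\in S_{d-e_i}.
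\end{equation}
Its \emph{ideal} is $(g_1,h_1,\dots,g_r,h_r)$. The \emph{strength} of $f$ is the smallest length of a decomposition of $f$. We write $X_\e\subset S_d$ for the closure of the set of forms with a decomposition of type $\e$.
\end{definition}

Strength was the main tool in the proof of Stillman's conjecture by Ananyan and Hochster \cite{AH}. Ballico, Bik, Oneto and Ventura \cite{BBOV} bounded the dimensions of the varieties $X_\e$ from above, and deduced that the strength of a general form, the \emph{generic strength}, is the smallest $r$ for which the inequality
\begin{equation}\label{subgeneric}
r(n-r)<\binom{n-r+d-1}{d}
\end{equation}
fails. For fixed $d$ it is $n-O(n^{1/(d-1)})$.

The varieties $X_\e$ had earlier been studied by Carlini, Chiantini and Geramita \cite{CCG}, in connection with complete intersections lying on hypersurfaces. Put
\[
F_\e(t)=\frac{\prod_{i=1}^r(1-t^{e_i})(1-t^{d-e_i})}{(1-t)^n}.
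\]
The \emph{truncation} of a power series is obtained by deleting all terms from the first non-positive coefficient onwards. The \emph{conjectured codimension} of $X_\e$ is the coefficient of $t^d$ in the truncation of $F_\e$. For $e_1=\dots=e_r$ this prediction is the two-factor case of the conjecture of Catalisano, Geramita, Gimigliano, Harbourne, Migliore, Nagel and Shin \cite{CGG} on secant varieties of varieties of reducible hypersurfaces. They proved it when $2r\le n+1$, when the $e_i$ are equal to $1$, and when $n=3$. The value $r=n/2$ is a natural barrier, since beyond it the factors cannot form a regular sequence. For even $d$ and $e_i=d/2$ we are dealing with sums of squares, whose uniqueness has been studied by Ottaviani and Turatti \cite{OT}.

For every type, the prediction is an instance of the conjecture of Fr\"oberg \cite{Fr}. That conjecture states that the quotient of $S$ by general forms of degrees $d_1,\dots,d_k$ has as its Hilbert series the truncation of $\prod_i(1-t^{d_i})/(1-t)^n$. It is known for $n\le 3$ \cite{Fr,An} and for $k\le n+1$. For forms of a single degree $e$, Hochster and Laksov \cite{HL} proved it in degree $e+1$. Nenashev \cite{Ne} proved it in degree $e+l$ outside a range of values of $k$ of width about $2\dim S_l$, which for large $n$ is informative when $l<e$; see also \cite{BC}. Boij, Dannetun and Lundqvist \cite{BDL} proved it up to degree $2e-1$ for large $n$. These many-variable results stop before degree $2e$, where the Koszul relations begin. Our problem always lies past that point, as $d\ge 2e_i$.

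We will use the following standard notion (see for instance \cite{Di}).

\begin{definition}
A sequence $w_1,\dots,w_k$ of forms of positive degrees $d_1,\dots,d_k$ is \emph{$d$-regular} if for all $i\in[k]$ and $j\le d$, multiplication by $w_i$ on $S/(w_1,\dots,w_{i-1})$ is injective from degree $j-d_i$ to degree $j$.
\end{definition}

The quotient by a $d$-regular sequence has Hilbert series $\prod_i(1-t^{d_i})/(1-t)^n$ modulo $t^{d+1}$.

\begin{lemma}\label{basic}
A sequence $w$ is $d$-regular if and only if its Koszul homology satisfies $H_1(w)_j=0$ for all $j\le d$. Hence $d$-regularity is an open condition, and is preserved by reordering, by passing to a subsequence, and by adding variables.
\end{lemma}

\begin{proof}
For $w'=(w_1,\dots,w_{k-1})$ there is an exact sequence
\[
H_1(w')_{j-d_k}\to H_1(w')_j\to H_1(w)_j\to (S/(w'))_{j-d_k}\to (S/(w'))_j,
\]
whose outer maps are multiplication by $\pm w_k$. If $w$ is $d$-regular, then $H_1(w)_j=0$ for $j\le d$ by induction on $k$. Conversely, if this vanishing holds, then the last map is injective for $j\le d$, and induction on $j$ gives $H_1(w')_j=0$ for $j\le d$. So $w$ is $d$-regular by induction on $k$. The remaining assertions follow from this equivalence and the definition.
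\end{proof}

Section \ref{constructions} lists the changes to a decomposition that a uniqueness statement has to allow, and Section \ref{statements} states our results. In Section \ref{deduction} we deduce the results on decompositions from a theorem on general forms. We prove a multilinear analogue of that theorem in Section \ref{multilinear}, and the theorem itself in Section \ref{general}. Section \ref{open} records what is left unsettled.

\section{Constructions of different decompositions of the same form}\label{constructions}

A decomposition \eqref{decomposition} can be modified in three ways without changing its type. We view $g$ and $h$ as column vectors, and all matrices below have homogeneous entries of the appropriate degrees.

\begin{construction}\label{change}
If $U$ is an invertible matrix over $S$, then we may replace $(g,h)$ by $(Ug,(U^{T})^{-1}h)$.
\end{construction}

\begin{construction}\label{koszul}
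If $C$ is a skew-symmetric matrix over $S$, then we may replace $h$ by $h+Cg$. For example,
\[
g_1h_1+g_2h_2=g_1(h_1+cg_2)+g_2(h_2-cg_1).
\]
\end{construction}

\begin{construction}
If exactly $k$ of the $e_i$ are equal to $d/2$, then the sum of the corresponding products is a non-degenerate quadratic form evaluated at $2k$ factors. We may apply to these factors any element of its orthogonal group.
\end{construction}

None of these operations changes the ideal of the decomposition. This leads to the following definition.

\begin{definition}
A type $\e$ is \emph{identifiable} if, for general $f\in X_\e$, all decompositions of $f$ of type $\e$ have the same ideal.
\end{definition}

The word ``general'' cannot be dropped, as $x_1x_2x_3$ has three decompositions of type $(1)$ with different ideals.

\section{Statements of main results}\label{statements}

Our first result covers every type whose length is below the generic strength.

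\begin{theorem}\label{strength}
For every $d\ge3$ there exists $n_0(d)$ such that the following holds. Let $n\ge n_0(d)$, let $1\le r<n$ satisfy \eqref{subgeneric}, and let $\e$ be any type of length $r$. Then $X_\e$ has the conjectured codimension, and $\e$ is identifiable.
\end{theorem}

Without linear factors, many more than $n$ products are needed to fill $S_d$. For $2\le e\le d$, let $\rho_{d,e}$ be the smallest positive root of
\begin{equation}\label{polynomial}
\sum_{0\le k\le d/e}\frac{d!}{k!\,(e!)^k\,(d-ke)!}\,(-x)^k.
\end{equation}
Its existence is part of Lemma \ref{threshold}.

\begin{theorem}\label{secant}
Let $2\le e\le d/2$ and $0<\varepsilon<1$, and let $n$ be large enough in terms of $d$ and $\varepsilon$. Put $r^*=\rho_{d,e}n^e/e!$ if $e<d/2$, and $r^*=\rho_{d,e}n^e/(2\cdot e!)$ if $e=d/2$. Let $\e=(e,\dots,e)$ have length $r$.
\begin{enumerate}
\item If $r\le(1-\varepsilon)r^*$, then $X_\e\ne S_d$ and $\e$ is identifiable.
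\item If $r\ge(1+\varepsilon)r^*$, then $X_\e=S_d$.
\end{enumerate}
In both cases $X_\e$ has the conjectured codimension.
\end{theorem}

For example, the number of products of a quadric and a cubic needed to write a general quintic is $\bigl(\frac{5-\sqrt{10}}{30}+o(1)\bigr)n^2$. We do not prove the conjecture of \cite{CGG} for $r=(1+o(1))r^*$, nor for small $n$.

Both theorems rest on a statement about general forms. For $\rho\in[0,\infty)^d$ define $P_j(\rho)$ by
\[
\sum_{j\ge0}P_j(\rho)\frac{t^j}{j!}=\exp\Bigl(t-\sum_{e=1}^d\rho_e\frac{t^e}{e!}\Bigr).
\]
Let $\Omega_d$ be the set of $\rho$ with $P_j(\rho)>0$ for all $j\le d$. It is open in $[0,\infty)^d$ and contains $0$. If $r_e=(\rho_e+o(1))n^e/e!$ for each $e$, then replacing $t$ by $t/n$ shows that
\begin{equation}\label{limit}
[t^j]\,\frac{\prod_e(1-t^e)^{r_e}}{(1-t)^n}=(P_j(\rho)+o(1))\frac{n^j}{j!}.
\end{equation}

\begin{theorem}\label{forms}
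Let $d\ge1$ and $\rho\in[0,\infty)^d$, and let $n$ be large enough in terms of $d$ and $\rho$. Consider a general sequence of forms, consisting of $r_e$ forms of degree $e$ for each $e\in[d]$.
\begin{enumerate}
\item If $\rho\in\Omega_d$ and $r_e\le\rho_en^e/e!$ for all $e$, then the sequence is $d$-regular.
\item If $\theta\rho\notin\Omega_d$ for some $0<\theta<1$, and $r_e\ge\rho_en^e/e!$ for all $e$, then the ideal that it generates contains $S_d$.
\end{enumerate}
\end{theorem}

For forms of a single degree, the threshold can be located as follows. Write $P_{j,e}(x)$ for $P_j(\rho)$ when $\rho_e=x$ and the other coordinates vanish, so that $P_{d,e}$ is the polynomial \eqref{polynomial}.

\begin{lemma}\label{threshold}
Let $2\le e\le d$. The root $\rho_{d,e}$ exists. If $0\le x<\rho_{d,e}$ then $P_{j,e}(x)>0$ for all $j\le d$, and if $x>\rho_{d,e}$ then $P_{j,e}(x)<0$ for some $j\le d$.
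\end{lemma}

\begin{proof}
We have $P_{j,e}=1$ for $j<e$, and for $j\ge e$ the generating function gives
\[
P_{j,e}=P_{j-1,e}-\binom{j-1}{e-1}xP_{j-e,e},\qquad P_{j,e}'=-\binom je P_{j-e,e}.
\]
Since $P_{e,e}=1-x$, there is a first $x_0>0$ at which some $P_{j,e}$ with $j\le d$ vanishes. At $x_0$ all these polynomials are nonnegative, so by the first identity their values are non-increasing in $j$. Thus $P_{d,e}(x_0)=0$ and $x_0=\rho_{d,e}$. If they are all nonnegative at some $x$, then the second identity and induction on $j$ show that they are all positive on $[0,x)$, so $x\le x_0$.
\end{proof}

Theorem \ref{forms} therefore proves Fr\"oberg's conjecture in any fixed degree $d$, for $k$ forms of degree $e$ and large $n$, unless $k=(1+o(1))\rho_{d,e}n^e/e!$. The Hilbert function is obtained exactly, with no error term.

\section{Deduction of the theorems on decompositions}\label{deduction}

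In this section we assume Theorem \ref{forms}. We start with a criterion based on the classical principle, going back to Terracini, that all decompositions of a general point give the same tangent space. It is used in a similar way in \cite{CC,OT}.

\begin{proposition}\label{criterion}
Suppose that for each integer $0\le j\le d/2$, general forms of degrees $e_1,d-e_1,\dots,e_r,d-e_r,d-j$ are $d$-regular. Then $X_\e\neq S_d$, it has the conjectured codimension, and $\e$ is identifiable.
\end{proposition}

\begin{proof}
Let $\mu(g,h)=\sum_ig_ih_i$. The image of the differential of $\mu$ at $(g,h)$ is $J_d$, where $J$ is the ideal of $(g,h)$. Take $(g,h)$ general. By hypothesis,
\begin{equation}\label{socle}
a\in S_j,\quad j\le d/2,\quad aS_{d-j}\subset J\qquad\Longrightarrow\qquad a\in J.
\end{equation}
For $j=0$ this gives $J_d\ne S_d$. So the coefficients of $F_\e$ up to degree $d$, which are the dimensions of the $(S/J)_j$, are positive. By generic smoothness, $X_\e$ has codimension $\dim(S/J)_d$, as conjectured.

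Generic smoothness also shows that $\mu$, as a map to $X_\e$, is smooth at \emph{every} point of the fibre over the general point $f=\mu(g,h)$. Hence the ideal $J'$ of any other decomposition of $f$ of type $\e$ satisfies $J'_d=J_d$. Let $I$ and $I'$ be generated by the factors of degree at most $d/2$ of the two decompositions. Then $I'\subset I$ by \eqref{socle}.

Suppose that $I'\ne I$, and let $j\le d/2$ be the first degree in which they differ. Each decomposition has exactly $\dim(I_j/S_1I_{j-1})$ factors of degree $j$, because the members of a $d$-regular sequence in these degrees are minimal generators. Those of the second decomposition do not span this quotient, so they are linearly dependent modulo $S_1I_{j-1}=S_1I'_{j-1}$. One of them is therefore a redundant generator of $J'$. Let $J^-$ be obtained by removing a generator of degree $j$ from $J$. General forms maximise the dimension of each graded part of the ideal they generate, so
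\[
\dim J'_d\le\dim J^-_d=\dim J_d-\dim(S/J^-)_{d-j}<\dim J_d,
\]
where the last step uses $J_d\ne S_d$. This contradiction shows that $I'=I$.

Let $w$ be the sequence of chosen generators of $I$, and express the generators of $I'$ in terms of $w$. The two decompositions then give $f=\sum_aw_au_a=\sum_aw_au_a'$, where $J=I+(u)$ and all $u'_a$ lie in $J'$. As $H_1(w)_d=0$, we have $u_a-u_a'\in I$. Hence $J\subset J'$, and equality follows because $\dim J_j$ is maximal for every $j\le d$.
\end{proof}

When all $e_i$ are less than $d/2$, the last paragraph says more precisely that the two decompositions are related by Constructions \ref{change} and \ref{koszul}.

\begin{proof}[Proof of Theorem \ref{secant}]
Let $r\le(1-\varepsilon)r^*$. Take $\rho_e=(1-\varepsilon/2)\rho_{d,e}$, and take the other coordinates of $\rho$ positive and small enough that $\rho\in\Omega_d$. In each sequence of Proposition \ref{criterion} there are at most $\rho_en^e/e!$ forms of degree $e$, and the other $O(n^e)$ forms have larger degree. The first item of Theorem \ref{forms} therefore verifies the hypothesis of that proposition.

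Let $r\ge(1+\varepsilon)r^*$. By the second item of Theorem \ref{forms}, general factors of degree $e$ already generate an ideal containing $S_d$. So the differential of $\mu$ is surjective and $X_\e=S_d$. To compare with the conjecture, write the number of these factors as $xn^e/e!$. If $x\ge2$, then the coefficient of $t^e$ in $F_\e$ is negative. If $(1+\varepsilon)\rho_{d,e}\le x\le2$, then some coefficient of degree at most $d$ is negative, by \eqref{limit}, Lemma \ref{threshold} and compactness. In both cases the conjectured codimension is $0$.
\end{proof}

Theorem \ref{strength} includes types with nearly all $e_i$ equal to $1$, which are too close to the threshold for Theorem \ref{forms}. For these we adapt the stationarity argument of \cite{Ne,BC}. Put
\[
q(x)=\frac{(x+1)(x+2)\cdots(x+d-1)}{d!}.
\]
The space of degree-$d$ forms in $m$ variables has dimension $mq(m)$, and \eqref{subgeneric} says that $r<q(n-r)$. Since $q$ has nonnegative coefficients,
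\begin{equation}\label{growth}
q(x)-q(y)\ge (x-y)x^{d-2}/d!\qquad\text{for }0\le y\le x.
\end{equation}

\begin{proposition}\label{critical}
Let $d\ge 3$, and let $J$ be generated by a $d$-regular sequence of fewer than $(n-1)/d!$ forms of degrees at least $2$. If $\ell n+n^2\le\dim(S/J)_d$, then the sequence remains $d$-regular after appending $\ell$ general forms of degree $d-1$.
\end{proposition}

\begin{proof}
For $h_1,h_2,\ldots\in S_{d-1}$, let $M_i:S_1^i\to(S/J)_d$ send $(y_a)$ to $\sum_ay_ah_a$, and put
\[
W_i=J_d+\sum_{a\le i}S_1h_a,\qquad U_i=\{y\in S_1:yS_{d-1}\subset W_i\}.
\]
Choose the $h_a$ general, so that the rank of $M_i$ and the dimension of $U_i$ take their general values for all $i\le\ell+n$. It suffices to prove that $M_\ell$ is injective.

If $M$ has maximal rank in a linear space of maps, then every map $M'$ of that space sends $\ker M$ into the image of $M$, since otherwise $M+\lambda M'$ would have larger rank for general $\lambda$. Applying this to the maps $(y_a)\mapsto y_bp$ with $p\in S_{d-1}$, we get
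\begin{equation}\label{kernel}
\ker M_i\subset U_i\times\dots\times U_i.
\end{equation}

Suppose that $M_i$ first fails to be injective at $i_0\le\ell$. Then $U_{i_0}\ne0$. Also $U_{i_0+n-1}\ne S_1$, because $(i_0+n-1)n<\dim(S/J)_d$. So there is $i\le i_0+n-2$ such that $U_i=U_{i+1}=:U$ has dimension $u\in[n-1]$.

The equality $U_{i+1}=U$ persists when $h_{i+1}$ is replaced by a general $h\in S_{d-1}$. For $y\in U$ we can write $yh=\sum_{a\le i}y_ah_a$ modulo $J$, and \eqref{kernel} for $M_{i+1}$ shows that all $y_a$ lie in $U$. By linearity in $h$,
\[
US_{d-1}\subset J_d+\sum_{a\le i}Uh_a.
\]
The left side has dimension $nq(n)-(n-u)q(n-u)$. Since $i\le q(n)$, the right side has dimension at most $\dim J_d+uq(n)$. Using \eqref{growth}, we obtain
\[
\dim J_d\ge(n-u)(q(n)-q(n-u))\ge(n-1)n^{d-2}/d!.
\]
This is impossible, as each generator of $J$ contributes at most $n^{d-2}$ to $\dim J_d$.
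\end{proof}

\begin{proof}[Proof of Theorem \ref{strength}]
Put $m=n-r$. Since $n<m+q(m)$, we may assume that $m$ is large in terms of $d$. Let $\ell$ be the number of $e_i$ equal to $1$, and let $k=r-\ell$.

The case $k=0$ is a standard incidence count, which we include. Fix an $m$-dimensional subspace $U\subset\C^n$. For $b<m$, the $m$-dimensional subspaces $U'$ meeting $U$ in dimension $b$ form a family of dimension $(m-b)(r+b)$. Vanishing on such a $U'$ imposes $mq(m)-bq(b)$ conditions on the forms vanishing on $U$. The second number exceeds the first by
\[
(m-b)(q(m)-r)+b\bigl(q(m)-q(b)-(m-b)\bigr),
\]
which is positive by \eqref{growth} once $m\ge d!$. So a general $f\in X_\e$ vanishes on exactly one $m$-dimensional subspace, and $X_\e$ has the conjectured codimension $mq(m)-mr$. The span of the $g_i$ is the annihilator of that subspace. Once the $g_i$ are chosen, the $h_i$ are determined modulo $(g_1,\dots,g_r)$. Thus $\e$ is identifiable.

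Now let $k\ge1$, so that $d\ge4$. We check the hypothesis of Proposition \ref{criterion}. After dividing by the linear factors we have $n'=m+k$ variables. We must show that $2k+1$ general forms with prescribed degrees in $[2,d]$, followed by $\ell<q(m)$ general forms of degree $d-1$, are $d$-regular.

Suppose first that $2k+1<(n'-1)/d!$. The $2k+1$ forms are then a regular sequence. By \eqref{growth}, the dimension of their quotient in degree $d$ exceeds $\ell n'$ by at least
\[
n'(q(n')-q(m))-(2k+1)(n')^{d-2}\ge k(n')^{d-2}\Bigl(\frac{n'}{d!}-3\Bigr)\ge (n')^2.
\]
Proposition \ref{critical} applies.

Otherwise $m\le\theta n'$, where $\theta=1-1/(3\cdot d!)$. Take $\rho_{d-1}=\theta/d$. When the other coordinates of $\rho$ vanish, we have $P_j=1$ for $j<d-1$, $P_{d-1}=1-\theta/d$ and $P_d=1-\theta$. We may therefore take these coordinates positive, depending only on $d$, with $\rho\in\Omega_d$. Now
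\[
\ell<q(\theta n')=(\theta^{d-1}+o(1))\frac{(n')^{d-1}}{d!},
\]
and the other $O(n')$ forms have degree at least $2$. The first item of Theorem \ref{forms} applies.
\end{proof}

\section{Simpler analogue for multilinear forms}\label{multilinear}

Let $T$ be a finite set, let $V_v$ be a finite-dimensional vector space for each $v\in T$, and write $V_B=\bigotimes_{v\in B}V_v$ for $B\subset T$. A \emph{system} consists of a linear map $\varphi_\s:G_\s\to V_\s$ for every non-empty $\s\subset T$.

For $B\subset T$ we define a complex $C(B)$. Its term $C_k(B)$ is the quotient of
\[
\bigoplus_{(\s_1,\dots,\s_k)}G_{\s_1}\otimes\dots\otimes G_{\s_k}\otimes V_{B\setminus(\s_1\cup\dots\cup\s_k)}
\]
by the relations saying that exchanging two of the first $k$ factors changes the sign. The sum is over sequences of pairwise disjoint non-empty subsets of $B$. The differential is $\sum_i(-1)^{i-1}\varphi_{\s_i}$. This is a multilinear part of a Koszul complex.

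We write $Q(B)=H_0(C(B))$. A complex is \emph{acyclic} if its homology vanishes in positive degrees, and a system is \emph{acyclic} if every $C(B)$ is. These are open conditions on the maps $\varphi_\s$.

Suppose that we enlarge one space $G_\tau$ to $G_\tau\oplus W$, extending $\varphi_\tau$, and call the new complexes $C^+(B)$. For $B\supset\tau$ there is an exact sequence
\begin{equation}\label{enlarge}
0\to C(B)\to C^+(B)\to W\otimes C(B\setminus\tau)[1]\to0,
\end{equation}
where $[1]$ raises homological degrees by one. If the enlarged system is acyclic, then so is $C(B\setminus\tau)=C^+(B\setminus\tau)$. The long exact sequence then shows that the original system is acyclic, and that the natural map $W\otimes Q(B\setminus\tau)\to Q(B)$ is injective. In particular, acyclicity is preserved when the $G_\s$ are replaced by subspaces.

Given weights $p_\s\ge0$, let $Z(B)$ be the sum of $\prod_{\s\in\mathcal M}(-p_\s)$ over all families $\mathcal M$ of pairwise disjoint non-empty subsets of $B$. For $v\in B$ we have
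\begin{equation}\label{recursion}
Z(B)=Z(B\setminus\{v\})-\sum_{v\in\s\subset B}p_\s Z(B\setminus\s).
\end{equation}
If $p_\s=\rho_{|\s|}$, then $Z(B)=P_{|B|}(\rho)$ by the exponential formula. These are the polynomials of Shearer's form of the local lemma \cite{Sh}, and the next inequality is standard in that setting.

\begin{lemma}\label{ratio}
If $Z$ is positive on all subsets of $B'$, and $\tau\subset B\subset B'$, then
\[
\frac{Z(B)}{Z(B\setminus\tau)}\ge\frac{Z(B')}{Z(B'\setminus\tau)}.
\]
\end{lemma}

\begin{proof}
We use induction on $|B'|$. By removing the elements of $\tau$ one at a time, we may assume that $\tau=\{v\}$. By \eqref{recursion}, the left side is
\[
1-\sum_{v\in\s\subset B}p_\s\frac{Z(B\setminus\s)}{Z(B\setminus\{v\})}.
\]
Replacing $B$ by $B'$ adds nonnegative terms to the sum. By the inductive hypothesis for $B'\setminus\{v\}$, it decreases none of the existing terms.
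\end{proof}

The following is a homological version of the theorem of He, Li, Sun and Zhang \cite{HLSZ} that Shearer's bound is tight for the quantum local lemma, as had been conjectured in \cite{SMLM}. The idea of splitting one tensor factor and reducing to critical weights on the others is theirs.

\begin{proposition}\label{shearer}
Suppose that the $p_\s$ are rational and that $Z(B)\ge0$ for all $B\subset T$. There exists $m_0$ such that, for every positive multiple $m$ of $m_0$, a general system with $\dim V_v=m$ and $\dim G_\s=p_\s m^{|\s|}$ is acyclic.
\end{proposition}

\begin{proof}
We use induction on $|T|$, the case $T=\emptyset$ being trivial. We take $m$ divisible enough for the finitely many requirements below. For proper subsets $B$ of $T$, a general $C(B)$ is acyclic by induction, and taking Euler characteristics gives $\dim Q(B)=Z(B)m^{|B|}$. It remains to find one system for which $C(T)$ is acyclic.

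Fix $v\in T$, put $T'=T\setminus\{v\}$, and choose the maps $\varphi_\s$ with $\s\subset T'$ general. By the exact sequence
\[
0\to V_v\otimes C(T')\to C(T)\to\bigoplus_{\s\ni v}G_\s\otimes C(T\setminus\s)[1]\to0,
\]
it suffices to choose the remaining maps so that
\begin{equation}\label{injective}
\bigoplus_{\s\ni v}G_\s\otimes Q(T\setminus\s)\to V_v\otimes Q(T')
\end{equation}
is injective. If $Z(T')=0$, then \eqref{recursion} gives $p_\s Z(T\setminus\s)=0$ for all $\s\ni v$, so the source of \eqref{injective} is zero. We may thus assume that $Z(T')>0$. By \eqref{recursion}, $Z$ is then positive on all subsets of $T'$.

For $\s\ni v$ put $\tau=\s\setminus\{v\}$ and
\[
\beta_\s=\frac{Z(T')}{Z(T'\setminus\tau)},\qquad\alpha_\s=\frac{p_\s}{\beta_\s}.
\]
We claim that for a general map $W_\s\to V_\tau$ from a space of dimension $\beta_\s m^{|\tau|}$, the induced map
\begin{equation}\label{piece}
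W_\s\otimes Q(T'\setminus\tau)\to Q(T')
\end{equation}
is injective. This is clear if $\tau=\emptyset$. Otherwise, increase $p_\tau$ by $\beta_\s$. For $\tau\subset B\subset T'$, this replaces $Z(B)$ by $Z(B)-\beta_\s Z(B\setminus\tau)$, which is nonnegative by Lemma \ref{ratio}. The other values on subsets of $T'$ are unchanged. By induction, a general system on $T'$ with $G_\tau$ enlarged to $G_\tau\oplus W_\s$ is acyclic, and the claim follows from \eqref{enlarge}.

By \eqref{recursion}, we have $\sum_{\s\ni v}\alpha_\s=1-Z(T)/Z(T')\le1$. We can therefore choose subspaces $Y_\s\subset V_v$ of dimensions $\alpha_\s m$ which are in direct sum. Take $G_\s=Y_\s\otimes W_\s$, with its natural map to $V_v\otimes V_\tau$. It has dimension $p_\s m^{|\s|}$. By \eqref{piece}, the summand indexed by $\s$ in \eqref{injective} injects into $Y_\s\otimes Q(T')$. Hence \eqref{injective} is injective.
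\end{proof}

We will also need to know that a little slack makes the exceptional systems very rare.

\begin{lemma}\label{codimension}
Suppose that there is an acyclic system with $\dim G_\s=g_\s+c$ for all $\s$. In the space $\prod_\s\Hom(\C^{g_\s},V_\s)$, the set $\mathcal B$ of systems which are not acyclic has codimension greater than $c$.
\end{lemma}

\begin{proof}
Let $(\Phi_\s)$ be the given system. Each $\Phi_\s$ is injective, as we see by replacing the other spaces $G_\tau$ by zero. Let $L$ be the linear space of systems $(\Phi_\s A_\s)$, where $A_\s\in\Hom(\C^{g_\s},\C^{g_\s+c})$. Such a system is acyclic whenever all $A_\s$ are injective. So $\mathcal B\cap L$ has codimension at least $c+1$ in $L$.

The set $\mathcal B$ is closed and invariant under scaling, so each of its irreducible components contains $0$ and hence meets $L$. By the affine dimension theorem, the codimension of a component is at least the codimension in $L$ of its intersection with $L$.
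\end{proof}

\section{Proof of the theorem on general forms}\label{general}

The Koszul complex of a sequence of forms, in degree $j$, is the symmetric part of a complex $C([j])$ in which all $\s$ of a given size carry the \emph{same} map. Proposition \ref{shearer} requires independent maps. To pass from one to the other, we let the map depend on a tuple of auxiliary points in a projective space. At distinct points the maps become independent. The locus where this fails has large codimension, and the acyclicity lemma of Peskine and Szpiro shows that such a locus creates no homology.

\begin{lemma}[\cite{PS}]\label{acyclicity}
Let $0\to F_s\to\dots\to F_0$ be a complex of finite free modules over a Noetherian local ring of depth at least $s$. If its homology modules in positive degrees have finite length, then it is acyclic.
\end{lemma}

\begin{proof}[Proof of the first item of Theorem \ref{forms}]
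Choose a rational point $p\in\Omega_d$ with $p_e>\rho_e$ for all $e$. Apply Proposition \ref{shearer} with $T=[d]$ and weights $p_{|\s|}$, taking $m$ large enough that
\[
g_e:=p_em^e-d>\rho_em^e\qquad\text{for all }e\in[d].
\]
Let $E=\C^m$. For $j\le d$, let $\mathcal P_j$ be the space of systems on $[j]$ with $V_v=E$ and $G_\s=\C^{g_{|\s|}}$. By Lemma \ref{codimension}, the set $\mathcal B_j\subset\mathcal P_j$ of systems which are not acyclic has codimension at least $d$.

\medskip
\noindent\emph{Step 1: a family of systems.} Let $R=\C[z_0,\dots,z_d]$ and $Y=\mathbb P^d$. For each $e\in[d]$ choose general symmetric tensors
\[
\gamma_{e,1},\dots,\gamma_{e,g_e}\in(E\otimes R_d)^{\otimes e}.
\]
Let $y=(y_1,\dots,y_j)\in Y^j$, with $j\le d$, and choose representatives of the $y_v$. For $\s\subset[j]$ of size $e$, evaluating $\gamma_{e,i}$ at $(y_v)_{v\in\s}$ gives an element of $E^{\otimes\s}$. By symmetry, this does not depend on an ordering of $\s$. We obtain a system $\gamma(y)\in\mathcal P_j$. Changing the representatives rescales its maps and does not affect acyclicity.

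If the $y_v$ are distinct, then the linear map $\gamma\mapsto\gamma(y)$ is onto $\mathcal P_j$. Indeed, choose $L_v\in R_d$ with $L_v(y_w)=1_{v=w}$. For $u_v\in E$, the sum of all permutations of $\bigotimes_{v\in\s}(u_v\otimes L_v)$ evaluates to $\bigotimes_{v\in\s}u_v$ on $\s$, and to zero on every other subset of the same size.

It follows that the pairs $(\gamma,y)$ with distinct $y_v$ and $\gamma(y)\in\mathcal B_j$ have codimension at least $d$. The diagonals $y_v=y_w$ have codimension $d$ in $Y^j$. By the theorem on dimensions of fibres, for our general $\gamma$ and all $j\le d$, the closed set
\[
\Sigma_j=\{y\in Y^j:\gamma(y)\in\mathcal B_j\}
\]
is empty or has codimension at least $d$.

\medskip
\noindent\emph{Step 2: an acyclic complex of vector bundles.} The complexes $C([j])$ of the systems $\gamma(y)$ are the fibres of a complex $\mathcal C$ of vector bundles on $Y^j$. It is defined by the formula of Section \ref{multilinear}, with $V_v$ replaced by the trivial bundle with fibre $E$, and $G_\s$ by
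\[
\C^{g_{|\s|}}\otimes\bigotimes_{v\in\s}\pi_v^*\mathcal O_Y(-d),
\]
where $\pi_v:Y^j\to Y$ is the $v$th projection. Its length is at most $j\le d$.

Outside $\Sigma_j$ the fibres are acyclic, so $\mathcal C$ is acyclic there by Nakayama's lemma. Suppose that its homology sheaves in positive degrees do not all vanish, and localise at the generic point of a component of the union of their supports. The local ring is regular of dimension at least $d$, and the positive-degree homology becomes non-zero of finite length. This contradicts Lemma \ref{acyclicity}. So $\mathcal C$ is acyclic on all of $Y^j$.

\medskip
\noindent\emph{Step 3: sections and symmetrisation.} By Serre's vanishing theorem, for all large $N$ and all $j\le d$ the complex
\[
D(j)=H^0\bigl(Y^j,\mathcal C\otimes\mathcal O(N,\dots,N)\bigr)
\]
is acyclic. Put $V=E\otimes R_N$. Then $D(j)$ is the complex $C([j])$ of the system with $V_v=V$ and with maps
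\begin{equation}\label{sections}
\C^{g_{|\s|}}\otimes R_{N-d}^{\otimes\s}\to V^{\otimes\s}
\end{equation}
given by multiplication, factor by factor, with the $\gamma_{|\s|,i}$.

Since the $\gamma_{e,i}$ are symmetric, the group $\mathfrak S_j$ acts on the complex $D(j)$ by permuting $[j]$. For the same reason, \eqref{sections} induces maps on coinvariants
\[
\psi_e:F_e:=\C^{g_e}\otimes\Sym^e(R_{N-d})\to\Sym^eV.
\]
The group $\mathfrak S_j$ is transitive on the sequences of disjoint sets $(\s_1,\dots,\s_k)$ with given sizes $e_1,\dots,e_k$. The stabiliser is $\mathfrak S_{e_1}\times\dots\times\mathfrak S_{e_k}\times\mathfrak S_{j-\sum e_i}$. The coinvariants of the corresponding direct sum are therefore
\[
F_{e_1}\otimes\dots\otimes F_{e_k}\otimes\Sym^{j-\sum e_i}V.
\]
Imposing the sign relations, we find that the coinvariants of $D_k(j)$ are the part of degree $j$ of $\Lambda^k(\bigoplus_eF_e)\otimes\Sym V$, where $F_e$ has degree $e$. The induced differential is the Koszul differential of $(\psi_e)$.

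Taking coinvariants is exact in characteristic zero. By Lemma \ref{basic}, the images under the $\psi_e$ of bases of the $F_e$ form a $d$-regular sequence in the polynomial ring $\Sym V$.

\medskip
\noindent\emph{Step 4: counting the forms.} Given a large $n$, let $N$ be maximal with $m\dim R_N\le n$. Since $\dim R_N$ is a polynomial in $N$, we have $\dim R_{N-d}=(1+o(1))n/m$. Hence
\[
\dim F_e=\Bigl(\frac{g_e}{m^e}+o(1)\Bigr)\frac{n^e}{e!}\ge\rho_e\frac{n^e}{e!}.
\]
Adding variables and passing to a subsequence gives a $d$-regular sequence in $S$ with the required degrees. By openness, a general sequence is $d$-regular.
\end{proof}

For the second item we show that few further forms suffice to remove a small quotient.

\begin{lemma}\label{finish}
Let $1\le e\le j$ and $1\le k\le n$, and let $W\subset S_j$ have codimension less than $\binom{k+j-1}{j}$. If $G$ is spanned by $kn^{e-1}$ general forms of degree $e$, then $W+GS_{j-e}=S_j$.
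\end{lemma}

\begin{proof}
By Borel's fixed point theorem, the closure of the $\mathrm{GL}_n$-orbit of $W$ in the Grassmannian contains a Borel-fixed subspace $W_0$. Such a subspace is spanned by a set of monomials which is closed under replacing a factor $x_b$ by $x_a$ with $a<b$.

If $W_0$ missed a monomial in $x_1,\dots,x_{n-k}$, then it would miss all $\binom{k+j-1}{j}$ monomials in the last $k$ variables. So every monomial that it misses involves one of those $k$ variables. Let $G_0$ be spanned by the monomials of degree $e$ which involve one of them. There are at most $kn^{e-1}$ such monomials, and $W_0+G_0S_{j-e}=S_j$.

This condition is open in $W_0$, so it holds for a translate of $W$. Translating back gives one suitable choice of forms for $W$, and hence a general choice is suitable.
\end{proof}

\begin{proof}[Proof of the second item of Theorem \ref{forms}]
Let $s\in(0,1)$ be the least number with $s\rho\notin\Omega_d$. Then $P_j(s\rho)=0$ for some $j\le d$, and consequently $\rho_e>0$ for some $e\le j$. Choose $0<\kappa<1/2$ with $2\kappa\le(1-s)\rho_e/e!$. Then choose $0<s'<s$ with $P_j(s'\rho)<\kappa^j$.

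Select $\lfloor s'\rho_in^i/i!\rfloor$ of the forms of each degree $i$. By the first item they are $d$-regular. By \eqref{limit}, for large $n$ the degree-$j$ part of their ideal has codimension less than $(\kappa n)^j/j!$. At least $2\kappa n^e$ general forms of degree $e$ have not been selected. Lemma \ref{finish} with $k=\lceil\kappa n\rceil$ shows that the whole ideal contains $S_j$, and hence $S_d$.
\end{proof}

\section{Open questions}\label{open}

The window in Theorem \ref{secant} comes from the slack required in Theorem \ref{forms}. A positive answer to the following would remove it.

\begin{question}
For fixed $d$ and large $n$, does Fr\"oberg's conjecture hold in degree $d$ for every number of forms of degrees at least $2$?
\end{question}

Our uniqueness statements compare decompositions of the same type. They do not rule out that a general member of $X_\e$ has a decomposition of another type which is no longer.

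\begin{question}
In the range of Theorem \ref{strength}, can $X_\e$ be contained in $X_{\e'}$ for a type $\e'$ of length at most $r$ which is not a reordering of $\e$?
\end{question}

Finally, the conjecture of \cite{CGG} also concerns products of three or more forms. The generators of the tangent ideal are then themselves products, so Theorem \ref{forms} does not apply to them.

\begin{question}
Does the first item of Theorem \ref{forms} remain true for general products of linear forms?
\end{question}

\begin{thebibliography}{99}

\bibitem{AH} T. Ananyan and M. Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. 33 (2020).

\bibitem{An} D. Anick, \emph{Thin algebras of embedding dimension three}, J. Algebra 100 (1986).

\bibitem{BBOV} E. Ballico, A. Bik, A. Oneto and E. Ventura, \emph{Strength and slice rank of forms are generically equal}, Israel J. Math. 254 (2023).

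\bibitem{BC} A. T. Blomenhofer and A. Casarotti, \emph{Nondefectivity of invariant secant varieties}, preprint (2023).

\bibitem{BDL} M. Boij, E. Dannetun and S. Lundqvist, \emph{Independence of generic forms and the Fr\"oberg conjecture}, preprint.

\bibitem{CCG} E. Carlini, L. Chiantini and A. V. Geramita, \emph{Complete intersections on general hypersurfaces}, Michigan Math. J. 57 (2008).

\bibitem{CGG} M. V. Catalisano, A. V. Geramita, A. Gimigliano, B. Harbourne, J. Migliore, U. Nagel and Y. S. Shin, \emph{Secant varieties of the varieties of reducible hypersurfaces in $\mathbb P^n$}, J. Algebra 528 (2019).

\bibitem{CC} L. Chiantini and C. Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{Di} C. Diem, \emph{Bounded regularity}, J. Algebra 423 (2015).

\bibitem{Fr} R. Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras}, Math. Scand. 56 (1985).

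\bibitem{HLSZ} K. He, Q. Li, X. Sun and J. Zhang, \emph{Quantum Lov\'asz local lemma: Shearer's bound is tight}, Proc. 51st ACM Symposium on Theory of Computing (2019).

\bibitem{HL} M. Hochster and D. Laksov, \emph{The linear syzygies of generic forms}, Comm. Algebra 15 (1987).

\bibitem{Ne} G. Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris 355 (2017).

\bibitem{OT} G. Ottaviani and E. Teixeira Turatti, \emph{Generalized identifiability of sums of squares}, preprint (2024).

\bibitem{PS} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).

\bibitem{SMLM} O. Sattath, S. C. Morampudi, C. R. Laumann and R. Moessner, \emph{When a local Hamiltonian must be frustration-free}, Proc. Natl. Acad. Sci. USA 113 (2016).

\bibitem{Sh} J. B. Shearer, \emph{On a problem of Spencer}, Combinatorica 5 (1985).

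\end{thebibliography}

\end{document}
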